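# Curves of genus three over finite fields: equidistribution of Serre's obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula for the number of genus 3 curves over $\mathbb F_p$ with a prescribed number of points. We show that for odd $q$, almost every isogeny class of abelian threefolds over $\mathbb F_q$ contains a Jacobian. We also prove the conjecture of Castryck, Folsom, Hubrechts and Sutherland on genus 2 Jacobians of prime order, and its analogue in genus 3. The main new idea is that Hecke correspondences preserve zeta functions but randomize Serre's obstruction.

## 1. Introduction

Throughout, $q$ is a power of an odd prime $p$, $g\ge2$, and $d=g(g+1)/2$. We write *ppav* for principally polarized abelian variety, and $f_A$ for the Weil polynomial of $A$. All counts of curves and ppavs, and all sums over them, are weighted by $1/\#\mathrm{Aut}$. Thus there are $q^d(1+O(q^{-1/2}))$ ppavs of dimension $g$ over $\mathbb F_q$. The letter $C$ denotes constants depending only on $g$, and $\ell$ denotes a prime.

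### Previous results

Deuring's class number formula counts the elliptic curves with a given number of points. It underlies the moment formulas of Birch, Ihara and Kaplan–Petrow [KP], and Gekeler [Ge] rewrote it as a product of local densities. In higher genus, Katz–Sarnak theory [KS] describes the trace of Frobenius on the scale $\sqrt q$ and modulo fixed integers, but it does not see individual values.

Genus 3 has a further difficulty, *Serre's obstruction* [La, Appendix]. If a ppav is geometrically the Jacobian of a plane quartic, then exactly one of it and its quadratic twist is a Jacobian over $\mathbb F_q$.

The best results I know of are the following.

* **Point counts.** Bergström, Howe, Lorenzo García and Ritzenthaler [BHLR] proposed a local limit law, which Ballini, Lombardo and Verzobio [BLV] corrected. Ma and Yap [MY] proved the corrected law over $\mathbb F_p$ on average over the trace, with error $(\log p)^{-1+\varepsilon}$, for ppavs and for genus 2 curves. In genus 3, because of Serre's obstruction, they obtained it only after symmetrizing under $t\mapsto -t$. They conjecture that it holds for every individual trace [MY, Conjecture 1.9].
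* **Isogeny classes.** The classes containing a Jacobian are known in dimension 2 [HNR]. In dimension 3, twisting and Howe's work on polarizations [Ho] show that asymptotically at least half of the classes contain one.
* **Prime orders.** Castryck, Folsom, Hubrechts and Sutherland conjectured an asymptotic formula for the probability that a genus 2 Jacobian has prime order [CFHS, Conjecture 2]. The methods of [AH] and [LPP] give lower bounds that lose powers of $\log p$.

### New results

Let $\mathrm{ST}$ be the density of the trace on $\mathrm{USp}_6$. For $\ell\neq p$, let $v_\ell(t)$ be the density at $t\in\mathbb Z_\ell$ of the trace of a random element of $\mathrm{GSp}_6(\mathbb Z_\ell)$ with multiplier $p$.

**Theorem A.** *As $p\to\infty$, uniformly in $t\in\mathbb Z$, the number of genus 3 curves over $\mathbb F_p$ with exactly $p+1-t$ points is*
$$p^{11/2}\Big(\mathrm{ST}(t/\sqrt p)\prod_{\ell\ne p}v_\ell(t)+o(1)\Big).$$
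*The same formula counts three-dimensional ppavs of trace $t$.*

This is the case $g=3$ of [MY, Conjecture 1.9]. The product is bounded above and below by positive constants, so the formula is a true asymptotic for $|t|\le(6-\varepsilon)\sqrt p$.

Let $A_g(f)$ and $M_3(f)$ count the ppavs and the genus 3 curves over $\mathbb F_q$ with Weil polynomial $f$.

**Theorem B.** *There is an absolute $\delta>0$ such that, for all odd $q$:*

1. $\sum_f|M_3(f)-A_3(f)|\ll q^{6-\delta}$.
2. *All but a proportion $O(q^{-\delta})$ of the isogeny classes of abelian threefolds over $\mathbb F_q$ contain the Jacobian of a smooth plane quartic over $\mathbb F_q$.*

For $\ell\ne p$ put $\kappa_\ell=(1-1/\ell)^{-1}\,\mathrm{Prob}(\det(1-\gamma)\neq0)$, where $\gamma\in\mathrm{GSp}_{2g}(\mathbb F_\ell)$ is uniform among the elements of multiplier $p$.

**Theorem C.** *For $g\ge2$ and any $B>0$, the probability that a $g$-dimensional ppav over $\mathbb F_p$ has prime order is*
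$$\frac{1}{g\log p}\prod_{\ell\neq p}\kappa_\ell+O_{g,B}\big((\log p)^{-B}\big).$$
*The same holds for Jacobians of curves of genus $g=2$ and $g=3$.*

The case of genus 2 proves [CFHS, Conjecture 2]. Theorem B comes from a general orthogonality theorem on the moduli stack $\mathcal A_g$.

**Theorem D.** *Let $U\subset\mathcal A_g$ be an open substack over $\mathbb Z[1/2N_0]$, dense in each fibre. Let $\sigma$ be a complex representation of $\pi_1(U)$ with finite image, and let $p\nmid 2N_0\,\#\mathrm{im}\,\sigma$. Suppose that each irreducible constituent of $\sigma$ on $U_{\overline{\mathbb F}_p}$ is ramified along some prime divisor of $\mathcal A_{g,\overline{\mathbb F}_p}$ that meets the ordinary locus. Then for every power $q$ of $p$,*
$$\sum_f\Big|\sum_{A\in U(\mathbb F_q),\ f_A=f}\mathrm{tr}\,\sigma(\mathrm{Frob}_A)\Big|\ll_{U,\sigma}q^{d-\delta},\qquad\delta=\delta(g)>0.$$

### Methods and scope

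Theorem D is proved by a variance argument for Hecke operators, modelled on the orthogonality criterion of Kátai and Bourgain–Sarnak–Ziegler.

A single trace has density about $p^{-1/2}$, which is the size of the Lang–Weil error, so Theorem A needs two more steps. We take high moments along an apartment of isogenies, in the spirit of Burgess's shifts. We then remove the Lang–Weil error using an auxiliary level structure and the congruence subgroup property.

The mass formula in §4 follows Kottwitz and [AAGG], and its generic case over $\mathbb F_p$ is proved in [MY]. The averaging in §5 has precedents in [DKS] and [MY].

The method does not reach curves of genus $g\geq4$, and it does not determine the maximal number of points in genus 3. Some constants are ineffective because we use Siegel's theorem.

## 2. Geometric preliminaries

Let $S\to\mathcal A_g$ be the Galois cover of level 4, which is a smooth scheme. We use the following facts from [FC].

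* A power of the Hodge bundle embeds the minimal compactification of $S$ in some $\mathbb P^N$.
* The covers of level prime to $p$ have smooth toroidal compactifications with relative normal crossings boundary.
* The geometric monodromy on $A[n]$ is $\mathrm{Sp}_{2g}(\mathbb Z/n)$ when $p\nmid n$.

Cohomology is always taken over $\overline{\mathbb F}_p$. The Hecke correspondence of $x\in\mathrm{Sp}_{2g}(\mathbb Q_\ell)$ replaces the Tate module $T_\ell A$ by the self-dual lattices in relative position $x$.

**Lemma 2.1.** *Let $D\subsetneq\mathcal A_{g,\overline{\mathbb F}_p}$ be a closed subset meeting the ordinary locus, and let $\ell\ne p$. Then $D$ is not stable under the correspondence of any $x\notin \mathrm{Sp}_{2g}(\mathbb Z_\ell)$.*

*Proof.* The elements $x$ whose correspondence preserves $D$ form a group, since $x$ and $x^{-1}$ lie in the same double coset. This group contains the maximal subgroup $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. If it were larger, it would be all of $\mathrm{Sp}_{2g}(\mathbb Q_\ell)$. The union of $D$ and its image under $(\ell,\dots,\ell)$-isogenies would then contain the $\ell$-power Hecke orbit of an ordinary point. Such an orbit is Zariski dense by Chai's theorem [Ch]. ∎

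Let $(U,\sigma,p)$ be as in Theorem D, and assume that the preimage of $U$ in $S$ is affine. Let $n$ be odd and prime to $p$. A *neighbour of level $n$* of $A$ is a ppav $A/H$, where $H$ is maximal isotropic in $A[n']$ for some $n'\mid n$. There are $O(n^C)$ of them. Let $U_n$ be the locus of those $A$ all of whose neighbours of level $n$ lie in $U$.

Call a lisse sheaf on $U_n$ with finite monodromy *admissible* if it becomes geometrically constant once we trivialize some prime-to-$p$ torsion of $A$ and trivialize $\sigma$ at every neighbour of level $n$.

**Lemma 2.2.** *The complement of $U_n$ has $O(n^Cq^{d-1})$ points over $\mathbb F_q$. Every admissible $\mathcal F$ satisfies $\sum_ih^i(U_n,\mathcal F)\ll n^C\,\mathrm{rank}\,\mathcal F$.*

*Proof.* We follow the method of [Ka1] and [Ko]. Let $X$ be the preimage of $U_n$ in $S_{\overline{\mathbb F}_p}$. It is affine, because its preimage at level $4n$ is an intersection of affine open sets. It suffices to bound Betti numbers on $X$ and on $S\setminus X$.

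Choose a form $\Phi$ of bounded degree on $\mathbb P^N$ that vanishes on the complement of $U$ in $S$ but on no component of $S$. Isogenies of degree prime to $p$ identify Hodge bundles. So the product of the values of $\Phi$ at all neighbours is a modular form of weight $O(n^C)$. By Koecher's principle it extends to a toroidal compactification, and hence its divisor has degree $O(n^C)$ in $\mathbb P^N$.

The set $S\setminus X$ is a union of components of this divisor. Its closure is therefore cut out by $N+1$ forms of degree $O(n^C)$. Katz's bound [Ka1] is polynomial in the degrees when the numbers of variables and equations are fixed. So $S\setminus X$, $X$, and the linear sections of $X$ have total compactly supported Betti number $O(n^C)$. This gives the first assertion.

Consider the Galois cover in the definition of admissibility. Its inertia groups at all points of the toroidal compactification have order prime to $p$. Indeed, inertia acts unipotently on prime-to-$p$ torsion, and the kernel of this action embeds in a power of $\mathrm{im}\,\sigma$. By Deligne's theorem on tame sheaves [Il], $\chi(X',\mathcal F)=\mathrm{rank}(\mathcal F)\chi(X')$ for every smooth linear section $X'$ of $X$.

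Write $b$ for the total Betti number with coefficients in $\mathcal F$. Cohomology of $X'$ vanishes above degree $\dim X'$. In lower degrees it injects into that of a general hyperplane section $X''$ [Ka2]. Hence $b(X')\le|\chi(X',\mathcal F)|+2b(X'')$, and induction on the dimension finishes the proof. ∎

The trace formula, Poincaré duality and Deligne's bound give
$$\Big|\sum_{A\in U_n(\mathbb F_q)}\mathrm{tr}(\mathrm{Frob}_A\mid\mathcal F)\Big|\le\sum_i h^i(U_n,\mathcal F^\vee)\,q^{d-i/2}.\tag{1}$$

**Serre's sign.** For $g=3$, let $U$ be the locus of geometric Jacobians of smooth plane quartics. Its preimage in $S$ is affine, because the moduli space of smooth quartics is affine. Its complement is the closure $\mathcal H$ of the hyperelliptic locus. This is an irreducible divisor, and it contains the products of three ordinary elliptic curves.

By the Torelli theorem, $\mathcal M_3\to\mathcal A_3$ is an étale double cover over $U$. Let $\mathrm{sgn}$ be its character, and put $\mathrm{sgn}(A)=0$ off $U$. The character is ramified along $\mathcal H$. Otherwise Zariski's main theorem would make the Torelli map étale at a general hyperelliptic curve, where its codifferential $\mathrm{Sym}^2H^0(\Omega)\to H^0(\Omega^{\otimes2})$ is not surjective.

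A point $A\in U(\mathbb F_q)$ has $1+\mathrm{sgn}(A)$ rational preimages. Therefore
$$\sum_f\Big|M_3(f)-A_3(f)-\sum_{f_A=f}\mathrm{sgn}(A)\Big|\ll q^5.\tag{2}$$
The same holds if $M_3$ counts only plane quartics.

## 3. Proof of Theorem D

Shrinking $U$ changes the sum by $O(q^{d-1})$. Treating finitely many $p$ separately, we may thus assume that Lemma 2.2 applies.

Let $\varphi(A)=\mathrm{tr}\,\sigma(\mathrm{Frob}_A)$, extended by zero, and put $\langle\varphi,\psi\rangle=q^{-d}\sum_A\varphi(A)\overline{\psi(A)}$. For squarefree $n$ prime to $2p$, define
$$\mathcal T_n\psi(A)=\sum_H\psi(A/H),$$
where $H$ runs over the Frobenius-stable Lagrangian subgroups of $A[n]$. The involution $(A,H)\mapsto(A/H,A[n]/H)$ shows that $\mathcal T_n$ is self-adjoint. Also $\mathcal T_\ell\mathcal T_{\ell'}=\mathcal T_{\ell\ell'}$ for $\ell\neq\ell'$.

Take $L>\max(2,\#\mathrm{im}\,\sigma)$, and let $\ell,\ell'$ range over the primes other than $p$ in $(L,2L]$.

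**Claim.** *If $\ell\neq\ell'$, then $\langle\mathcal T_\ell\varphi,\mathcal T_{\ell'}\varphi\rangle\ll L^Cq^{-1/2}$.*

Put $n=\ell\ell'$. Let $Z$ be the moduli stack of pairs $(A,H)$, with its two finite étale maps $p_1=A$ and $p_2=A/H$ to $\mathcal A_g$. It is geometrically connected. On $U_n$, the function $\bar\varphi\,\mathcal T_n\varphi$ is the trace function of the admissible sheaf $p_{1*}(p_1^*\sigma^\vee\otimes p_2^*\sigma)$. By Lemma 2.2 and (1), it suffices to show that $p_1^*\sigma$ and $p_2^*\sigma$ have no common geometric constituent.

The group $\mathrm{Sp}_{2g}(\mathbb Z/n)$ is generated by elements of orders $\ell$ and $\ell'$. So it has no nontrivial quotient in common with the geometric image of $\sigma$. Pullback by $p_i$ therefore does not shrink that image, and irreducible constituents stay irreducible.

Suppose that $p_1^*\sigma_1\cong p_2^*\sigma_2$ for constituents $\sigma_1,\sigma_2$. Let $D_i$ be the ramification divisor of $\sigma_i$. Since the $p_i$ are étale, $p_1^{-1}D_1=p_2^{-1}D_2$. Thus for every $(n,\dots,n)$-isogeny $A\to A'$ we have $A\in D_1$ if and only if $A'\in D_2$. Using dual isogenies, we see that $D_1$ is stable under composites of two such isogenies. These composites include the correspondence of $\mathrm{diag}(\ell I,\ell^{-1}I)$. This contradicts Lemma 2.1 and proves the claim.

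Next, $\mathcal T_\ell1$ is the permutation character on Lagrangians. The group $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ has one orbit on Lagrangians and $g+1$ orbits on pairs of them. By (1),
$$\langle\mathcal T_\ell1-1,\mathcal T_{\ell'}1-1\rangle\ll\mathbf 1_{\ell=\ell'}+L^Cq^{-1/2}.$$
Since $|\mathcal T_\ell\varphi|\ll\mathcal T_\ell1$, we also have $\|\mathcal T_\ell\varphi\|^2\ll1+L^Cq^{-1/2}$.

Let $\mathcal T$ be the average of the $\mathcal T_\ell$. Expanding the squares gives
$$\|\mathcal T\varphi\|^2+\|\mathcal T1-1\|^2\ll\frac{\log L}{L}+L^Cq^{-1/2}.$$
Now let $\psi$ be any function of $f_A$ with $|\psi|\le1$. Isogenies preserve $f_A$, so $\mathcal T\psi=\psi\,\mathcal T1$. Hence
$$\langle\varphi,\psi\rangle=\langle\varphi,\psi\,(1-\mathcal T1)\rangle+\langle\mathcal T\varphi,\psi\rangle\ll\Big(\frac{\log L}L+L^Cq^{-1/2}\Big)^{1/2}.$$
Take $L$ to be a small power of $q$, and take $\psi$ to be the phase of the inner sum in Theorem D. ∎

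Theorem B(1) follows from Theorem D and (2).

## 4. The size of an isogeny class

### 4.1. Coefficients

For $a\in\mathbb Z^g$ put
$$f_a(x)=x^{2g}+a_1x^{2g-1}+\dots+a_gx^g+qa_{g-1}x^{g-1}+\dots+q^g=x^gh_a(x+q/x).$$
Write the roots as $\alpha_j$ and $\bar\alpha_j=q/\alpha_j$. Put $\beta_j=\alpha_j+\bar\alpha_j$ and
$$\Delta=\prod_j(\alpha_j-\bar\alpha_j)\prod_{i<j}(\beta_i-\beta_j).$$
The Galois group of $f_a$ lies in $W=\{\pm1\}^g\rtimes S_g$. Let $R_a$ be the Artin representation given by the reflection representation of $W$. Put $r_a(\ell)=\mathrm{tr}\,R_a(\mathrm{Frob}_\ell)$ if $\ell\nmid q\,\mathrm{disc}f_a$, and $r_a(\ell)=0$ otherwise. This depends only on $a\bmod\ell$.

Call $a$ *generic* if all $|\alpha_j|=\sqrt q$, $p\nmid a_g$, and the Galois group is $W$. By Honda–Tate theory, $f_a$ then belongs to a simple ordinary isogeny class.

All Weil polynomials lie in the box $\mathcal B=\{a:|a_i|\le\binom{2g}iq^{i/2}\}$, which has size $\asymp q^{d/2}$. For $g=3$ and $|t|\le6\sqrt q$, let $\mathcal B_t$ be the slice $a_1=-t$. We write $\mathcal B'$ for either $\mathcal B$ or such a slice.

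**Lemma 4.1.**

1. *Let $\ell\nmid2q$, and let $\mathcal C$ be a conjugacy class of $W$. The proportion of residue classes of the free coordinates of $\mathcal B'$ modulo $\ell$ for which $f_a$ is squarefree with Frobenius class $\mathcal C$ is $\#\mathcal C/\#W+O(\ell^{-1/2})$. In particular, $r_a(\ell)$ has mean $O(\ell^{-1/2})$.*
2. *The Galois group is $W$ for all but a proportion $O(q^{-1/9})$ of $\mathcal B'$.*
3. *For generic $a$, the generic $a'$ with $R_{a'}\cong R_a$ form a proportion $O(q^{-1/9})$ of $\mathcal B'$.*

*Proof.* The splitting cover is obtained from the affine space of the $\beta_j$, or from the plane $\beta_1+\beta_2+\beta_3=t$, by adjoining the square roots of the $\beta_j^2-4q$. These functions have reduced divisors with no common components. So the cover is geometrically irreducible with group $W$, and Lang–Weil gives (1).

By the large sieve, a subset of $\mathcal B'$ has density $O(q^{-1/9})$ if it omits a fixed positive proportion of the classes modulo all but $O(\log q)$ primes $\ell\le q^{1/8}$. A proper subgroup of $W$ misses a conjugacy class, which gives (2). In (3), for each $\ell\nmid q\,\mathrm{disc}f_a$, the vector $a'$ must avoid one of the two Frobenius classes $\pm1\in W$. ∎

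### 4.2. Local densities

Put $\nu_\infty(a)=(2\pi)^{-g}q^{-d/2}|\Delta|$ if all $|\alpha_j|=\sqrt q$, and $\nu_\infty(a)=0$ otherwise. By Weyl's integration formula, this is the density of the coefficients $(a_iq^{-i/2})$ for Haar measure on $\mathrm{USp}_{2g}$. On its support, $\nu_\infty^2$ is a fixed polynomial in these coordinates, and it vanishes on the boundary. So $\nu_\infty$ is Hölder continuous of exponent $1/2$.

Let $G=\mathrm{Sp}_{2g}$, with invariant volume form $\omega_G$. Transport this form to the variety $G^{(q)}$ of similitudes of multiplier $q$. Let $\mathfrak c:G^{(q)}\to\mathbb A^g$ send a matrix to its coefficient vector $a$. Define $\nu_\ell$ to be the density of the image under $\mathfrak c$ of the measure
$$|q|_\ell^d\,|\omega_G|_\ell\big/\mathrm{vol}\,G(\mathbb Z_\ell)$$
on the integral matrices in $G^{(q)}(\mathbb Q_\ell)$. For $\ell\neq p$ this measure is the invariant probability measure.

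**Lemma 4.2.** *Parts (1)–(3) hold uniformly whenever the multiplier is an $\ell$-adic unit.*

1. *The function $\nu_\ell$ is continuous on $\mathbb Z_\ell^g$, with $\nu_\ell=1+O(1/\ell)$ and $\nu_\ell\gg1$.*
2. *If $\ell\nmid\mathrm{disc}f_a$, then $\nu_\ell(a)$ is the Euler factor $L_\ell(1,R_a)$.*
3. *There is $c=c(g)\in(0,1)$ such that $\nu_\ell$ is constant on each class modulo $\ell^k$, apart from classes of total measure $O(\ell^{-ck})$. For $g=3$ this also holds on each slice $a_1=-t$.*
4. *The two bounds in (1) hold for $\nu_p(a)$ when $p\nmid a_g$.*

*Proof.* The map $\mathrm{GSp}_{2g}\to\mathbb A^g\times\mathbb G_m$ given by $\mathfrak c$ and the multiplier is flat [St]. In characteristic zero its fibres are étale locally products of smooth varieties and nilpotent cones. They therefore have rational singularities, by Kostant and Hesselink.

For such a map, Cluckers, Glazer and Hendel [CGH, Theorem A] prove that the density is continuous. They also prove that the normalized fibre counts modulo $\ell^k$ and modulo $\ell$ differ by $O(1/\ell)$, uniformly in $\ell$, $k$ and the fibre.

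Over $\mathbb F_\ell$, the semisimple elements of a fibre form one $G(\mathbb F_\ell)$-orbit. Their centralizer $Z\subset G$ is connected and reductive of rank $g$, and it has $\ell^{\dim Z-g}$ rational unipotent elements. The normalized count modulo $\ell$ is therefore $\ell^{\dim Z}/\#Z(\mathbb F_\ell)=1+O(1/\ell)$.

Each fibre also contains a rational regular element, at which $\mathfrak c$ is smooth [St]. This gives the lower bound for the finitely many small $\ell$, and proves (1). If $f_a$ is squarefree modulo $\ell$, then $\mathfrak c$ is smooth along the fibre and $Z$ is a torus. This gives (2).

For (3), recall that $\mathfrak c$ is smooth off the discriminant in every characteristic. So a fixed power $\mathrm{disc}^m$ lies in the ideal generated by its Jacobian minors. By Hensel's lemma, $\nu_\ell$ is constant on classes modulo $\ell^{2mj+1}$ on which $\mathrm{ord}_\ell\,\mathrm{disc}\le j$. The discriminant has bounded degree and is nonzero modulo $\ell$, also on each slice. So the set where $\mathrm{ord}_\ell\,\mathrm{disc}>j$ has measure $O(\ell^{-c'(j+1)})$ for some $c'>0$.

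For (4), an integral matrix with $p\nmid a_g$ splits $\mathbb Z_p^{2g}$ canonically into two Lagrangians. It is invertible on one and topologically nilpotent on the other. So it is $G(\mathbb Z_p)$-conjugate to $\mathrm{diag}(u,q\,{}^tu^{-1})$, with $u\in\mathrm{GL}_g(\mathbb Z_p)$ unique up to conjugacy. The conjugation map has Jacobian of constant absolute value $q^d$. Thus $\nu_p$ is the density of $a$ for Haar-random $u$.

The map from the characteristic polynomial of $u$ to $a$ is congruent to the identity modulo $q$, so it preserves measure. Now apply the proof of (1) to $\mathrm{GL}_g$. ∎

### 4.3. The mass formula

Products over $\ell$ are taken in increasing order.

**Proposition 4.3.** *Let $f_a$ be a squarefree Weil polynomial of an abelian variety, and suppose that $p\nmid a_g$ or $q=p$. Then*
$$A_g(f_a)\le2^g\,q^{d/2}\nu_\infty(a)\prod_\ell\nu_\ell(a).$$
*If $a$ is generic, then $A_g(f_a)=q^{d/2}\nu_\infty(a)\prod_\ell\nu_\ell(a)$.*

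*Proof.* Fix a polarized variety $(A_0,\lambda_0)$ in the class. Its endomorphism algebra $K=\mathbb Q[\alpha]$ is a product of $r\le g$ CM fields. Let $F$ be the real subalgebra, and let $\mathbf T$ be the norm-one torus of $K/F$.

For every $\ell$ we have a symplectic Tate space $V_\ell$, free of rank one over $K_\ell$. At $\ell=p$ we use the Dieudonné module if $q=p$. In the ordinary case we use the sum of the étale Tate space and its dual.

By Tate's theorem, the ppavs in the class correspond to pairs $(\xi,(\Lambda_\ell))$ modulo $K^\times$. Here $\xi\in F$ is totally positive. Each $\Lambda_\ell\subset V_\ell$ is a lattice stable under $\alpha$ and $\bar\alpha$, self-dual for $\xi\lambda_0$, and standard for almost all $\ell$.

*The local count.* The fibre $\mathfrak c^{-1}(a)$ is a homogeneous space under $G$ with stabilizer $\mathbf T$. Define a rational invariant form $\omega_{\mathbf T}$ by $\omega_G/\omega_{\mathbf T}=\omega_G/da$. Put $\omega^0=\bigwedge dx_j/x_j$ in eigenvalue coordinates on $\mathbf T$. Weyl's Jacobian is $\pm q^{-d}\Delta^2$, and $da=\pm\Delta\,\omega^0$. Hence
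$$\omega_{\mathbf T}=\pm q^d\Delta^{-1}\omega^0,\qquad\mathrm{vol}\,\mathbf T(\mathbb R)=q^{d/2}/\nu_\infty(a).$$

For $\xi\in F_\ell^\times/NK_\ell^\times$ put $m_\ell(\xi)=\sum_\Lambda\mathrm{vol}_{\omega_{\mathbf T}}(\mathrm{Stab}\,\Lambda)^{-1}$. The sum runs over stable self-dual lattices modulo $\mathbf T(\mathbb Q_\ell)$. The pairs $(\xi,\Lambda)$ parametrize the $G(\mathbb Z_\ell)$-orbits of integral points of the fibre. Each orbit has volume $\mathrm{vol}\,G(\mathbb Z_\ell)/\mathrm{vol}(\mathrm{Stab}\,\Lambda)$. Therefore
$$\nu_\ell(a)=|q|_\ell^d\sum_\xi m_\ell(\xi)=|\Delta|_\ell\sum_{(\xi,\Lambda)}\mathrm{vol}_{\omega^0}(\mathrm{Stab}\,\Lambda)^{-1}.\tag{3}$$

*The global count.* The Tamagawa number of $\mathbf T$ is $2^r$, and its convergence factors are the $L_\ell(1,R_a)$. Counting lattices adelically gives
$$A_g(f_a)=\frac{2^r}{\mathrm{vol}\,\mathbf T(\mathbb R)}\sum_{\xi\in F^\times_{>0}/NK^\times}\ \prod_\ell m_\ell(\xi).$$
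By Hasse's norm theorem, $\xi$ is determined by its local classes. Summing over all collections of local classes and using (3) gives the upper bound.

Suppose that $a$ is generic, so that $r=1$. Let $\chi$ be the quadratic character of $K/F$. The collections that occur are exactly those with $\prod_\ell\chi_\ell(\xi_\ell)=1$.

The restriction of $\chi$ to the idèles of $\mathbb Q$ corresponds to the field generated by $\prod_j(\alpha_j-\bar\alpha_j)$. This field is quadratic, because the Galois group is $W$, so it ramifies at some prime $\ell_0$. Choose $u\in\mathbb Z_{\ell_0}^\times$ with $\chi_{\ell_0}(u)=-1$. Scaling a form by a unit preserves self-duality, so $m_{\ell_0}(u\xi)=m_{\ell_0}(\xi)$. The restricted sum is thus exactly half of the unrestricted sum. ∎

The function $L(s,R_a)$ is a product of $L$-functions of nontrivial quadratic Hecke characters. Lemma 4.2 and the Brauer–Siegel theorem therefore give
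$$\prod_{\ell\ne p}\nu_\ell(a)=q^{o(1)}.\tag{4}$$

### 4.4. Proof of Theorem B(2)

There are $\asymp q^3$ isogeny classes of threefolds, and $O(q^{5/2})$ of them are not ordinary [DH]. By Lemma 4.1, all but $O(q^{3-1/9})$ classes are generic.

Let $\delta$ be as in Theorem B(1). Since $\nu_\infty^2$ is a fixed nonzero polynomial on its support, only $O(q^{3-\eta})$ classes have $\nu_\infty<q^{-\delta/3}$, for some $\eta>0$. Every other generic class has $A_3(f)\gg q^{3-\delta/2}$, by Proposition 4.3, Lemma 4.2(4) and (4).

Apply Theorem B(1) with $M_3$ counting plane quartics. A class containing no quartic Jacobian contributes all of $A_3(f)$ to the sum. So only $O(q^{3-\delta/2})$ of the remaining classes contain none. Decreasing $\delta$ finishes the proof. ∎

## 5. Averaging the Euler product

From now on $q=p$. Write $\mathbb E$ for the mean over $\mathcal B'$, and $\mathbb E^*$ for the same mean with the nongeneric terms replaced by zero.

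For $\ell\ne p$, let $v_\ell$ be the integral of $\nu_\ell$ over the free coordinates of $\mathcal B'$. It equals $1$ for the full box and $v_\ell(t)$ for a slice. Lemmas 4.1 and 4.2 give $v_\ell=1+O(\ell^{-3/2})$ and $v_\ell\gg1$. Thus $v=\prod_{\ell\ne p}v_\ell\asymp1$.

Let $\rho_{\ell^k}$ be the average of $\nu_\ell/v_\ell$ over classes modulo $\ell^k$, minus its average over classes modulo $\ell^{k-1}$. Both averages are taken in the free coordinates. Put $\rho_n=\prod_{\ell^k\|n}\rho_{\ell^k}$.

The function $\rho_n$ is periodic modulo $n$. Distinct $\rho_n$ are orthogonal, and $\rho_1=1$. Lemma 4.2 gives $\rho_{\ell^k}\ll1/\ell$ and $\|\rho_{\ell^k}\|_2^2\ll\ell^{-2-c(k-1)}$. Hence
$$\rho_n\ll1,\qquad\sum_nn^{c/2}\|\rho_n\|_2^2\ll1.\tag{5}$$

**Proposition 5.1.** *Given $B$, let $z=(\log p)^{B'}$ with $B'$ sufficiently large, and put $\rho=\sum_{n\le z}\rho_n$. Then*
$$\mathbb E^*\Big|\prod_\ell\nu_\ell-v\rho\Big|\ll(\log p)^{-B},\qquad\mathbb E\,\rho^2\ll1.$$

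*Proof.* The second bound follows from (5) and periodicity. We prove the first in two steps.

*Step 1: the primes above $z$.* We show that
$$\mathbb E^*\Big|\sum_{\ell>z}r_a(\ell)/\ell\Big|\ll z^{-1/2}.\tag{6}$$
By Lemma 4.1(1) and periodicity, the range $z<\ell\le p^{1/8}$ has mean square $O(1/z+p^{-1/4})$. For any fixed $\varepsilon>0$, the range $\ell>\exp(p^\varepsilon)$ contributes $O(1/p)$. This follows from the prime ideal theorem for Hecke characters [IK, Chapter 5] and Siegel's bound for the exceptional zero.

Split the remaining range into $O(p^\varepsilon)$ blocks, each contained in an interval $(N,2N]$. Let $\Sigma_a$ be the sum over one block. Extend $r_a$ multiplicatively to squarefree integers, and by zero to the others. Fix a large even $k$ and put $Y=(2N)^k$. Separating the terms with a repeated prime gives
$$\Sigma_a^k=\sum_{n\le Y}c_nr_a(n)+O(1/N),\qquad c_n\ll1/Y,$$
where $c_n$ does not depend on $a$. By Cauchy–Schwarz,
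$$(\mathbb E^*\Sigma_a^k)^2\ll N^{-2}+Y^{-1}\,\mathbb E_a^*\mathbb E^*_{a'}\sum_nr_a(n)r_{a'}(n)e^{-n/Y}.$$

Suppose that $R_a\not\cong R_{a'}$. These representations are irreducible, self-dual and induced from quadratic characters. By Mackey's formula, $L(s,R_a\otimes R_{a'})$ is a product of Hecke $L$-functions of nontrivial characters, with conductors $O(p^C)$. The Dirichlet series of $r_ar_{a'}$ is this $L$-function times a factor that is holomorphic and $O(p^C)$ on $\Re s\ge3/4$. Shifting the contour bounds the inner sum by $O(p^CY^{3/4})$, with $C$ independent of $k$.

The pairs with $R_a\cong R_{a'}$ have density $O(p^{-1/9})$ by Lemma 4.1(3). For them the inner sum is $O(Y(\log Y)^{g^2})$.

Since $Y\ge p^{k/8}$, choosing $k$ large and then $\varepsilon$ small gives $\mathbb E^*\Sigma_a^k\ll p^{-1/36}$. So $\mathbb E^*|\Sigma_a|\ll p^{-1/(36k)}$. If also $\varepsilon<1/(72k)$, summing over the blocks proves (6).

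By Lemma 4.2,
$$\log\prod_{\ell>z}\nu_\ell(a)=\sum_{\ell>z}r_a(\ell)/\ell+O\Big(\frac{\log p}z\Big).$$
Both the full product and the product over $\ell\le z$ are $O((\log p)^C)$, since $L(1,R_a)\ll(\log p)^g$. By (6), we may replace the first by the second at mean cost $O((\log p)^Cz^{-1/2})$. Also $\prod_{\ell\le z}v_\ell=v+O(z^{-1/2})$.

*Step 2: the primes up to $z$.* For each $\ell\le z$, replace $\nu_\ell$ by its average over classes modulo $\ell^{k}$, where $k$ is now minimal with $\ell^{ck}\ge z^3$. By Lemma 4.2(3), this changes the product only on a set of density $O(z^{-2})$.

Expand the resulting product of the factors $\nu_\ell/v_\ell=1+O(1/\ell)$. The terms involving more than $J=\sqrt{\log p}$ primes contribute $O(2^{-J}(\log z)^C)$. What remains is $\sum_{n\in\mathcal N}\rho_n$, where $\mathcal N$ contains every $n\le z$ and consists of integers of size $p^{o(1)}$.

The free sides of $\mathcal B'$ have length at least $\sqrt p$. So periodicity, orthogonality and (5) give
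$$\mathbb E\Big|\sum_{n\in\mathcal N,\ n>z}\rho_n\Big|^2\ll z^{-c/2}+p^{-1/2+o(1)}.$$
Taking $B'$ large proves the proposition. ∎

The nongeneric $a$ with $\nu_\infty(a)>0$ have density $O(p^{-1/9})$. For $1<n\le z$, the function $\rho_n$ has mean zero, so Hölder continuity gives $\mathbb E\,\nu_\infty\rho_n\ll p^{-1/5}$. Propositions 4.3 and 5.1 and a Riemann sum now give
$$\sum_{a\in\mathcal B_t\text{ generic}}A_3(f_a)=p^{11/2}\Big(\mathrm{ST}(t/\sqrt p)\prod_{\ell\neq p}v_\ell(t)+O((\log p)^{-B})\Big).\tag{7}$$

On the full box, the same argument shows that the generic classes contain $p^d(1+O((\log p)^{-B}))$ ppavs. Comparison with the total number of ppavs then bounds the nongeneric classes. Hence, for every $g\geq2$,
$$\sum_{a\in\mathcal B}\big|A_g(f_a)-p^{d/2}\nu_\infty(a)\rho(a)\big|\ll p^d(\log p)^{-B}.\tag{8}$$

## 6. Proof of Theorem A

In this section $g=3$ and $p$ is large. By (2) and (7), Theorem A follows from Propositions 6.1 and 6.2 below.

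### 6.1. The exceptional classes

**Proposition 6.1.** *The ppavs of trace $t$ with nongeneric Weil polynomial number $O(p^{11/2-1/10})$.*

*Proof.* We have $h_a=x^3+a_1x^2+(a_2-3p)x+a_3-2pa_1$.

**Squarefree polynomials.** Here $A_3(f_a)\ll p^{3+\varepsilon}\nu_p(a)$ by Proposition 4.3 and (4). To bound $\nu_p$, choose $b\in\mathbb Z_p^\times$ outside $O(1)$ residue classes, and put $\alpha'=(b+\alpha)/(b+\bar\alpha)$. This is a unit of $\mathbb Z_p[\alpha,\bar\alpha]$ with $\alpha'\bar\alpha'=1$.

Every lattice counted in (3) for $\alpha$ is also counted for $\alpha'$. So Lemma 4.2(1), with multiplier 1, gives $\nu_p(a)\ll|\Delta(\alpha)/\Delta(\alpha')|_p$. Up to units,
$$\alpha_j'-\bar\alpha_j'=\alpha_j-\bar\alpha_j,\qquad\beta_i'-\beta_j'=(\beta_i-\beta_j)\big((b^2+p)(\beta_i+\beta_j)+b(\beta_i\beta_j+4p)\big).$$
For suitable $b$ we obtain $\nu_p(a)\ll p^e$, where
$$e=\sum_{i<j}\min\big(\mathrm{ord}_p(\beta_i+\beta_j),\ \mathrm{ord}_p(\beta_i\beta_j+4p)\big).$$

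If at most one $\beta_j$ is a nonunit, then $e=0$. By Lemma 4.1, the nongeneric classes of this kind contribute $O(p^{11/2-1/9+\varepsilon})$.

Otherwise $p$ divides both $a_2$ and $a_3$, which leaves $O(\sqrt p)$ polynomials. The integer $\prod_{i<j}(\beta_i+\beta_j)=h_a(t)$ is $O(p^{3/2})$. If it is nonzero, then $e\le1$, and the contribution is $O(p^{9/2+\varepsilon})$. If it is zero, then $h_a=(x-t)(x^2-jp)$ with $j\in\{1,2,3\}$. In that case $e\le2$, and the contribution is $O(p^{5+\varepsilon})$.

**Polynomials with a repeated root.** Now $h_a=(x-\beta)^2(x-\beta')$ or $h_a=(x^2-4p)(x-\beta')$, with $\beta,\beta'\in\mathbb Z$. There are $O(\sqrt p)$ such classes of trace $t$. It suffices to show that each contains $O(p^{19/4+\varepsilon})$ ppavs.

For an elliptic curve $E/\mathbb F_p$ put $m(E)=[\mathrm{End}\,E:\mathbb Z[\alpha]]$. There is a cyclic isogeny of degree $m(E)$ from $E$ to a curve $E^\flat$ whose Tate modules are free over $\mathbb Z_\ell[\alpha]$. We need four facts. All maps are defined over $\mathbb F_p$.

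(i) In an isogeny class, $m(E)$ takes $O(p^\varepsilon)$ values. By the class number bound, the value $m$ is taken $O(p^{1/2+\varepsilon}/m)$ times. Hence $\sum_E\sum_{n\le N}(n,m(E))^2\ll Np^{1/2+\varepsilon}$.

(ii) For $p\nmid n$, the module $E[n]$ has $O(n^{1+\varepsilon}(n,m(E))^2)$ automorphisms of determinant one. Indeed, modulo $n/(n,m(E))$ each of them comes from $\mathrm{End}\,E$.

(iii) Let $\Gamma$ be a $\mathbb Z[\alpha]$-module that embeds in $(\mathbb Z/n)^2$ as a group, with $p\nmid n$. Then $\#\mathrm{Hom}(\Gamma,E)\le\#\Gamma\cdot(n,m(E))^2$. Indeed, $\#\mathrm{Hom}(\Gamma,E^\flat)=\#\Gamma$ because $\mathbb Z[\alpha]$ is Gorenstein, and the kernel of $E\to E^\flat$ is cyclic.

(iv) A variety $P\sim E^r$ with a polarization of degree $n^2$ contains an elliptic curve of degree $O(n^{1/r}\sqrt p)$. To see this, give $\mathrm{Hom}(E^\flat,P)$ the quadratic form defined by pulling back the polarization. For an isogeny $\phi:(E^\flat)^r\to P$, the sublattice $\mathbb Z[\alpha]^r$ has index $\deg\phi$ and Hermitian determinant $n\deg\phi$. So the whole lattice, of rank $2r$, has covolume $O(np^{r/2})$. Now apply Minkowski's theorem.

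Each $A$ in our classes contains an elliptic curve $E_1$ of trace $\beta'$ and degree $n\ll\sqrt p$. When $\beta=\beta'$ this is (iv). Otherwise $E_1$ is unique, and its orthogonal complement $P$ meets it in $E_1[n]$. This group is killed by $\beta-\beta'$ in the first family and by $\alpha-\bar\alpha$ in the second. Either condition gives $n\le4\sqrt p$.

In every case, $A$ is determined by $E_1$, its polarized complement $(P,\lambda)$, and an anti-isometry $E_1[n]\to\ker\lambda$. By (i) and (ii), it suffices to show that for each $n$ there are $O(p^{13/4+\varepsilon})$ choices of $(P,\lambda)$.

In the first family, (iv) gives an elliptic curve $E_2\subset P$ of degree $n_2\ll p^{3/4}$. Let $E_3$ be its complement in $P$. Given $n$, the pair $(P,\lambda)$ is determined by $n_2$, $E_2$, $E_3$, the group $\Gamma=E_2\cap E_3\subset E_2[n_2]$, and the map $\Gamma\to E_3$. The sum of $\#\Gamma$ over all subgroups of $(\mathbb Z/n_2)^2$ is $O(n_2^{2+\varepsilon})$. So (i) and (iii) bound the number of choices by
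$$p^{1/2+\varepsilon}\cdot p^{3/2}\cdot p^{3/4}p^{1/2}=p^{13/4+\varepsilon}.$$

In the second family, $\mathrm{End}^0P$ is a totally definite quaternion algebra over $\mathbb Q(\sqrt p)$. The class number formula of [XYY] shows that there are $O(p^{2+\varepsilon})$ varieties $P$. Any two of our polarizations on $P$ differ by a central element $x$ such that $nx$ is integral of norm $n^2$. Modulo automorphisms this leaves $O(p^\varepsilon)$ polarizations. ∎

### 6.2. Cancellation of the sign at a single trace

**Proposition 6.2.** *Uniformly in $t$, the sum of $\mathrm{sgn}(A)$ over the ppavs of trace $t$ is $o(p^{11/2})$.*

*Proof.* Say that $f$ *splits at $\ell$* if it has six distinct roots in $\mathbb F_\ell$. By Lemma 4.1(1), the density of the $a\in\mathcal B_t$ that split at no odd prime $\ell\le y$ tends to zero as $y\to\infty$, uniformly for $p$ large in terms of $y$. By Propositions 5.1 and 6.1 and Cauchy–Schwarz, so does the number of corresponding ppavs divided by $p^{11/2}$.

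It therefore suffices to fix an odd prime $\ell$ and prove
$$\sum_{f\text{ of trace }t,\text{ split at }\ell}\ \Big|\sum_{f_A=f}\mathrm{sgn}(A)\Big|=o(p^{11/2}).\tag{9}$$

**Shifts.** If $f_A$ splits at $\ell$, there are exactly 48 ordered decompositions
$$T_\ell A=\bigoplus_{i=1}^3(L_i\oplus L_i')$$
into Frobenius-stable lines such that the three planes are mutually orthogonal. For $u\in\mathbb Z^3$, the self-dual lattice $\bigoplus(\ell^{u_i}L_i\oplus\ell^{-u_i}L_i')$ defines a ppav $A_u$, again with a decomposition. This gives an action of $\mathbb Z^3$ on decomposed ppavs, and the action preserves weights and Weil polynomials.

Put
$$M=\lceil(\log p)^{2/3}\rceil,\qquad I=\{0,\dots,M-1\}^3,\qquad n=\ell^{2M}=p^{o(1)}.$$
By invariance under the action, we may replace $\mathrm{sgn}(A)$ in (9) by
$$Q=\frac1{\#I}\sum_{u\in I}\mathrm{sgn}(A_u),$$
averaged over the 48 decompositions.

For $u\in I$, the ppav $A_u$ is a neighbour of level $n$, and it depends only on the induced decomposition of $A[n]$. Let $X\to U_n$ be the finite étale cover parametrizing such decompositions of $A[n]$. It is geometrically connected.

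Let $m$ be a prime of size $p^{\theta}$, where $\theta>0$ is small and fixed. Let $X_t\subset X(\mathbb F_p)$ consist of the points whose trace is congruent to $t$ modulo $m$. For $\eta>0$ and $k\ge1$ we have $|Q|\le\eta+\eta^{-2k}Q^{2k}$. By (7), Proposition 6.1 and Lemma 2.2, the left side of (9) is
$$\ll\eta\,p^{11/2}+p^{5+o(1)}+\eta^{-2k}\sum_{X_t}Q^{2k}.\tag{10}$$

**The key estimate.** We claim that for every nonempty $V\subset I$,
$$\sum_{X_t}\ \prod_{u\in V}\mathrm{sgn}(A_u)\ll n^C\big(m^{-1}p^{11/2}+m^Cp^5\big).\tag{11}$$

Assume this for now. For small $\theta$, the right side is $p^{11/2-\theta+o(1)}$. Take $k=\lceil\log p/\log\log p\rceil$ and expand $Q^{2k}$. The tuples in which every $u$ occurs an even number of times form a proportion at most $(2k/\#I)^k\le1/p$. They contribute at most $p^{5+o(1)}$. All other tuples are covered by (11).

For fixed $\eta$ we have $\eta^{-2k}=p^{o(1)}$. So (10) is $O(\eta p^{11/2})+o(p^{11/2})$, which proves (9). It remains to prove (11). Let $\mathcal L$ be the rank one sheaf on $X$ with trace function $\prod_{u\in V}\mathrm{sgn}(A_u)$.

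**Vanishing of $H^0$.** Consider the divisors $\{A_u\in\mathcal H\}$ on the finite étale cover of $\mathcal A_3$ that extends $X$. We show that no two of them share a component.

If those for $u\neq u'$ did, the generic hyperelliptic Jacobian would have a Hecke neighbour in $\mathcal H$ of the nontrivial relative position determined by $u'-u$. The hyperelliptic family has geometric monodromy $\mathrm{Sp}_6(\mathbb Z_\ell)$ for every odd $\ell\neq p$ [AP]. So all neighbours in that relative position would lie in $\mathcal H$. This contradicts Lemma 2.1.

Hence $\mathcal L$ is ramified along $\{A_u\in\mathcal H\}$ for each $u\in V$. It is therefore geometrically nontrivial, and it stays so after adding any level structure prime to $p$.

**The action on $H^1$.** Let $S'$ be a geometric component of the moduli scheme of level $4nm$, and let $X'\subset S'$ be the preimage of $U_n$. Then $X'$ covers $X$, and $\mathrm{Sp}_6(\mathbb F_m)$ acts on $X'$ over $X$. We show that this group acts trivially on $H^1(X',\mathcal L)$.

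We first use constant coefficients. There is an exact sequence
$$0\to H^1(S',\mathbb F_2)\to H^1(X',\mathbb F_2)\to\bigoplus_D\mathbb F_2,$$
where $D$ runs over the components of $S'\setminus X'$.

By the toroidal compactification, the first group is the same as in characteristic zero. It is therefore $\mathrm{Hom}(\Gamma(4nm),\mathbb F_2)$, where $\Gamma(4nm)\subset\mathrm{Sp}_6(\mathbb Z)$ is the principal congruence subgroup. By the congruence subgroup property [BMS], each such homomorphism extends to the closure of $\Gamma(4nm)$ in $\mathrm{Sp}_6(\widehat{\mathbb Z})$. It kills the factor at $m$, which is a pro-$m$ group. So $\mathrm{Sp}_6(\mathbb F_m)$ acts trivially on the first group.

The group also fixes each $D$. Indeed, the image of $D$ at level $4n$ maps to $\mathcal H$ by an isogeny that identifies $m$-torsion. This cover of $\mathcal H$ is dominated by the cover of level $4n^2$, whose Galois group has order prime to $m$. The monodromy of $\mathcal H$ modulo $m$ is $\mathrm{Sp}_6(\mathbb F_m)$ [AP], and that group is generated by elements of order $m$. So the monodromy remains full on the cover, whose preimage in $S'$ is therefore irreducible.

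It follows that elements of order $m$ act trivially on $H^1(X',\mathbb F_2)$. Now we use the standard comparison of a sign local system with constant coefficients modulo 2. Realize $\mathcal L$ over $\mathbb Z_2$. Its reduction is constant, so $H^1(X',\mathcal L)/2$ injects into $H^1(X',\mathbb F_2)$. An automorphism of odd order of a finitely generated $\mathbb Z_2$-module is trivial if it is trivial modulo 2. Hence $\mathrm{Sp}_6(\mathbb F_m)$ acts trivially on $H^1(X',\mathcal L)$.

**Conclusion.** Let $\tau$ be a representation of $\mathrm{GSp}_6(\mathbb F_m)$ with no $\mathrm{Sp}_6(\mathbb F_m)$-invariants. The last two steps show that
$$H^0(X,\mathcal L)=0,\qquad H^0(X,\mathcal L\otimes\tau^\vee)=H^1(X,\mathcal L\otimes\tau^\vee)=0.$$
On the coset of multiplier $p$, the indicator function of $\mathrm{tr}=t$ equals its mean, which is $O(1/m)$, plus a combination $\sum c_\tau\,\mathrm{tr}\,\tau$ of such representations. Here $\sum|c_\tau|\dim\tau\ll m^C$.

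Push these sheaves forward to $U_n$, where they are admissible, and apply Lemma 2.2 and (1). The mean contributes $O(n^Cm^{-1}p^{11/2})$. The other terms contribute $O(n^Cm^Cp^5)$. This proves (11), and with it Theorem A. ∎

## 7. Proof of Theorem C

We have $\#A(\mathbb F_p)=f_a(1)=p^g+1+\sum_iw_ia_i$, where $w_i=p^{g-i}+1$ for $i<g$ and $w_g=1$. For $a\in\mathcal B$, these values lie in an interval $(X,X+H]$ with $X\sim p^g$ and $H\asymp p^{g-1/2}$.

Let $\Lambda$ be the von Mangoldt function. Once $a_1,\dots,a_{g-1}$ are fixed, only $O(\log p)$ values of $a_g$ give proper prime powers. By (8), it therefore suffices to evaluate
$$p^{-d/2}\sum_{n\le z}\ \sum_{a\in\mathcal B}\nu_\infty(a)\rho_n(a)\Lambda(f_a(1))\tag{12}$$
up to an arbitrary negative power of $\log p$.

Put $\Lambda_n(x)=\frac n{\phi(n)}\mathbf 1_{(x,n)=1}$. Let $\Lambda^\sharp=\Lambda_P$, where $P$ is the product of the primes below $\exp((\log X)^{1/10})$. By [MSTT, Theorem 1.1(ii)], which applies for $X^{5/8+\varepsilon}\le H\le X^{1-\varepsilon}$, every $B_1$ satisfies
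$$\sup_\xi\Big|\sum_{X<x\le X+H}(\Lambda-\Lambda^\sharp)(x)\,e(\xi x)\Big|\ll H(\log X)^{-B_1}.\tag{13}$$

**Replacing $\Lambda$ by $\Lambda^\sharp$.** Cut $\mathcal B$ into $(\log p)^{O(1)}$ boxes on which $\nu_\infty$ is constant to the required accuracy. Expand each $\rho_n$ into additive characters $e(\theta\cdot a)$. By Fourier inversion and (13), the replacement is justified once we know that
$$\int_0^1\prod_{i=1}^g\min\big(p^{i/2},\|\theta_i+\xi w_i\|^{-1}\big)\,d\xi\ll\frac{p^{d/2}}H(\log p)^g.\tag{14}$$

Take dyadic parameters $1\le Y_i\ll p^{i/2}$. The condition $\|\theta_i+\xi w_i\|\le1/Y_i$ defines intervals of length $O(1/(w_iY_i))$, spaced $1/w_i$ apart. For $i\geq2$, each of them meets $O(1+p/Y_i)$ intervals for the index $i-1$. Starting from $i=g$, the set satisfying all $g$ conditions has measure
$$\ll(w_1Y_1)^{-1}\prod_{i\ge2}(1+p/Y_i).$$
Multiplying by $\prod_iY_i$ gives $w_1^{-1}\prod_{i\ge2}(Y_i+p)\ll p^{d/2}/H$. Summing over the parameters proves (14).

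**The main term.** Sum over $a_g$ in residue classes modulo $n$. The fundamental lemma of the sieve [IK, Chapter 6] replaces $\Lambda^\sharp$ by $\Lambda_n$ with negligible error. Thus (12) becomes the sum over $n\le z$ of the means of $\rho_n(a)\Lambda_n(f_a(1))$ modulo $n$.

This mean is multiplicative in $n$. It equals $\kappa_\ell-1$ for $n=\ell$, and it vanishes for $n=\ell^k$ with $k\ge2$.

To estimate $\kappa_\ell$, let $j=\dim\ker(\gamma-1)$. The symplectic group has two orbits on vectors and $O(\ell)$ orbits on pairs of vectors. Burnside's lemma for a coset shows that $\ell^j$ has mean 2 and that $\ell^{2j}$ has mean $O(\ell)$. It follows that $\mathrm{Prob}(j\ge1)=1/\ell+O(\ell^{-2})$, and so $\kappa_\ell=1+O(\ell^{-2})$.

The sum over $n\le z$ is therefore $\prod_{\ell\ne p}\kappa_\ell+O(z^{-1/2})$. Since $\log f_a(1)=g\log p+O(p^{-1/2})$, this proves Theorem C for ppavs.

For genus 2, the Torelli map is an open immersion whose complement has $O(p^2)$ points. For genus 3, apply Theorem B(1). ∎

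In [CFHS], curves are sampled through squarefree sextics. That measure differs from ours by $O(1/p)$ in total variation. Their constant $c_p$ is, by construction, $\prod_{\ell\neq p}\kappa_\ell$ up to a factor $1+O(p^{-2})$. The density of primes in the Hasse–Weil interval is asymptotic to $1/(2\log p)$, by (13) and the fundamental lemma. So Theorem C gives their Conjecture 2.

## References

[AAGG] J. Achter, S. A. Altuğ, L. Garcia, J. Gordon, *Counting abelian varieties over finite fields via Frobenius densities*, arXiv:1905.11603.

[AH] L. Adleman, M.-D. Huang, *Primality testing and abelian varieties over finite fields*, Lecture Notes in Math. 1512 (1992).

[AP] J. Achter, R. Pries, *The integral monodromy of hyperelliptic and trielliptic curves*, Math. Ann. 338 (2007).

[BHLR] J. Bergström, E. Howe, E. Lorenzo García, C. Ritzenthaler, *Refinements of Katz–Sarnak theory for the number of points on curves over finite fields*, Canad. J. Math.

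[BLV] F. Ballini, D. Lombardo, M. Verzobio, *On the L-polynomials of curves over finite fields*, arXiv:1807.07370.

[BMS] H. Bass, J. Milnor, J.-P. Serre, *Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\ge3$) and $\mathrm{Sp}_{2n}$ ($n\ge2$)*, Publ. Math. IHÉS 33 (1967).

[CFHS] W. Castryck, A. Folsom, H. Hubrechts, A. Sutherland, *The probability that the number of points on the Jacobian of a genus 2 curve is prime*, Proc. London Math. Soc. 104 (2012); arXiv:1101.4792.

[CGH] R. Cluckers, I. Glazer, Y. Hendel, *A number theoretic characterization of E-smooth and (FRS) morphisms*, Algebra Number Theory 17 (2023); arXiv:2103.00282.

[Ch] C.-L. Chai, *Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli*, Invent. Math. 121 (1995).

[DH] S. DiPippo, E. Howe, *Real polynomials with all roots on the unit circle and abelian varieties over finite fields*, J. Number Theory 73 (1998).

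[DKS] C. David, D. Koukoulopoulos, E. Smith, *Sums of Euler products and statistics of elliptic curves*, Math. Ann. 368 (2017).

[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[Ge] E.-U. Gekeler, *Frobenius distributions of elliptic curves over finite prime fields*, Int. Math. Res. Not. (2003).

[HNR] E. Howe, E. Nart, C. Ritzenthaler, *Jacobians in isogeny classes of abelian surfaces over finite fields*, Ann. Inst. Fourier 59 (2009).

[Ho] E. Howe, *Principally polarized ordinary abelian varieties over finite fields*, Trans. Amer. Math. Soc. 347 (1995).

[IK] H. Iwaniec, E. Kowalski, *Analytic number theory*, AMS, 2004.

[Il] L. Illusie, *Théorie de Brauer et caractéristique d'Euler–Poincaré (d'après P. Deligne)*, Astérisque 82–83 (1981).

[Ka1] N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).

[Ka2] N. Katz, *Affine cohomological transforms, perversity, and monodromy*, J. Amer. Math. Soc. 6 (1993).

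[Ko] E. Kowalski, *The large sieve, monodromy and zeta functions of curves*, J. reine angew. Math. 601 (2006).

[KP] N. Kaplan, I. Petrow, *Elliptic curves over a finite field and the trace formula*, arXiv:1510.03980.

[KS] N. Katz, P. Sarnak, *Random matrices, Frobenius eigenvalues, and monodromy*, AMS, 1999.

[La] K. Lauter, with an appendix by J.-P. Serre, *Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields*, J. Algebraic Geom. 10 (2001).

[LPP] H. W. Lenstra, J. Pila, C. Pomerance, *A hyperelliptic smoothness test, II*, Proc. London Math. Soc. 84 (2002).

[MSTT] K. Matomäki, X. Shao, T. Tao, J. Teräväinen, *Higher uniformity of arithmetic functions in short intervals I. All intervals*, Forum Math. Pi 11 (2023); arXiv:2204.03754.

[MY] Z. Y. Ma, J. W. Yap, with an appendix by J. Achter and J. Gordon, *On the pointwise convergence of the number of abelian varieties over $\mathbb F_p$ with fixed trace*, arXiv:2601.20824.

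[St] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).

[XYY] J. Xue, T.-C. Yang, C.-F. Yu, *On superspecial abelian surfaces over finite fields*, Doc. Math. 21 (2016).
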